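\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Quasilinear waves without decay]
{Global Regularity and Scattering for General Quasilinear Wave Equations
with Unweighted Data: The Sharp Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study general quasilinear and fully nonlinear wave equations on $(n+1)$
dimensional Minkowski space, for data that are small in an unweighted Sobolev
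space. No decay rate, angular regularity or null structure is assumed. For
quadratic nonlinearities with scalar principal part we prove global regularity
and scattering when $n\geqslant 6$, and we show that this fails when
$2\leqslant n\leqslant 5$. For systems with two different metrics it fails in
every dimension $n\geqslant 2$. For cubic derivative nonlinearities we prove it
in the physical dimension $n=3$, which is also optimal. The main step is an
energy estimate that is uniform in time and loses only a small power of the
frequency.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the dimensions in which a general nonlinear wave equation
has global solutions for all small smooth data of finite energy. The equations
have the form
\begin{equation}\label{eq}
 \Box u=F(U),\qquad U=(u,\partial u,\nabla\partial u),
\end{equation}
where $u:\R^{1+n}\to\R^\ell$, $\Box=\partial_t^2-\Delta$ and
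$\partial=(\partial_t,\nabla)$. The function $F$ is smooth near the origin and
vanishes there to second order. We call the principal part \emph{symmetric} if
the matrices $\partial F/\partial(\partial_j\partial_\alpha u)$ are symmetric,
and \emph{scalar} if they are multiples of the identity. After solving for
$\partial_t^2u$, the scalar class contains every single equation
$\Box u=F(u,\partial u,\partial^2u)$, and every system
\begin{equation}\label{geom}
 g^{\alpha\beta}(u,\partial u)\,\partial_\alpha\partial_\beta u
 =\mathcal N(u,\partial u)
\end{equation}
in which $g(0,0)$ is the Minkowski metric and $\mathcal N$ vanishes to second
order.

The classical theory rests on decay of the data at spatial infinity. Klainerman
\cite{K80} proved global existence for quadratic derivative nonlinearities when
$n\geqslant6$; see also \cite{KP,Sh}. His vector field method \cite{K85} lowered
this to $n\geqslant4$, and dependence on $u$ itself is treated in \cite{Hor}.
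These results need integrability better than $L^2$, or weights. The approach
through local energy decay \cite{MS} still needs the weighted derivatives
$x_i\partial_j-x_j\partial_i$.

Sterbenz set out to replace decay by microlocal analysis, for equations with no
special structure. He obtained global regularity and scattering in a translation
and scale invariant Besov space when $n\geqslant6$ \cite{St1}. With one angular
derivative he reached $n=4$, which covers the Yang--Mills equations in the Lorentz
gauge \cite{St2}. The scale invariant theory of the $(4+1)$ dimensional
Yang--Mills equations has since been carried to the energy space \cite{KrT,OT}.
All of these equations are semilinear, and second derivatives in the nonlinearity
are expressly excluded in \cite{St2}.

Quasilinear equations meet a different obstacle. The energy inequality asks for a
bound on $\partial g$ in $L^1_tL^\infty_x$. In every dimension, however, the best
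such norm available for free waves with unweighted data is $L^2_tL^\infty_x$,
because they can focus infinitely often. This is enough for cubic nonlinearities
when $n\geqslant4$. For the minimal surface equation see Stefanov \cite{Stef}, who
also treats radial data when $n=3$. For general data in three dimensions the
$L^2_tL^\infty_x$ estimate fails by a logarithm \cite{KM}, and that argument gives
only almost global existence. See \cite{GLY} and its references for recent work on
weakly decaying data, and \cite{IT} for the parallel programme on cubic dispersive
equations. We know of no published global result for general quadratic quasilinear
wave equations on Minkowski space with unweighted data.

The following heuristic shows where the threshold lies. A wave of unit frequency
and unit energy, confined to directions of aperture $\theta$, has amplitude
$\theta^{(n-1)/2}$ for a time $\theta^{-2}$. It changes the logarithm of the energy
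of a high frequency ray travelling with it by $\theta^{(n-5)/2}$. Along a straight
ray these changes cancel. But the metric can bend the ray through a fixed total
angle, and each deflection by $\theta$ spoils one cancellation. This allows
$\theta^{-1}$ encounters of square summable sizes, with total effect
$\theta^{(n-6)/2}$. We prove that the resulting threshold is the true one.

\begin{thm}[Quadratic equations]\label{T1}
Let $n\geqslant6$, let $N\geqslant10n$ be an integer, and let \eqref{eq} have
scalar principal part. There are $\epsilon_0,C>0$ such that, if
$u(0)\in\dot H^1$ and
\begin{equation}\label{small}
 \epsilon:=\|\partial u(0)\|_{H^N}\leqslant\epsilon_0,
\end{equation}
then \eqref{eq} has a unique global solution with $\partial u\in C(\R;H^N)$. It
satisfies
\begin{equation}\label{bound}
 \sup_t\|\partial u(t)\|_{H^{N-1}}\leqslant C\epsilon,
\end{equation}
and there are solutions of $\Box u^\pm=0$ such that
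\begin{equation}\label{scat}
 \lim_{t\to\pm\infty}\|\partial(u-u^\pm)(t)\|_{H^{N-1}}=0.
\end{equation}
\end{thm}

\begin{thm}[Cubic equations in three dimensions]\label{T2}
The same statement holds for $n=3$ if $F=F(\partial u,\nabla\partial u)$ vanishes
to third order and the principal part is symmetric.
\end{thm}

Neither the restriction on the dimension in Theorem \ref{T1} nor the one on the
principal part can be removed.

\begin{thm}[Sharpness]\label{T3}
In each of the following classes there is a system \eqref{eq} which, for every $N$,
has solutions that blow up in finite time from Schwartz data arbitrarily small in
$H^{N+1}\times H^N$:
\begin{enumerate}
\item scalar principal part, for each $2\leqslant n\leqslant5$;
\item diagonal principal part, for each $n\geqslant2$.
\end{enumerate}
\end{thm}

\begin{rem}
The Einstein equations in wave coordinates (see \cite{LR}) have the form
\eqref{geom}, also when coupled to a Yang--Mills field in the Lorentz gauge. For
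$n\geqslant6$, Theorem \ref{T1} therefore gives global, asymptotically free
solutions near Minkowski space under the sole smallness assumption \eqref{small}.
We do not discuss geodesic completeness. Theorem \ref{T2} applies to timelike
minimal graphs over $\R^{1+3}$ of any codimension.
\end{rem}

\begin{rem}
When $n=5$, every semilinear system $\Box u=F(\partial u)$ has global solutions
under \eqref{small}, by the endpoint $L^2_tL^4_x$ Strichartz estimate. The five
dimensional example in Theorem \ref{T3} relies on the bending of rays. Theorem
\ref{T2} is optimal too: we shall see that \eqref{bound} fails for a cubic system
when $n=2$.
\end{rem}

\begin{rem}
Unlike \cite{St1,St2}, we use many derivatives, and the norm in \eqref{small} is
not scale invariant. We have not tried to lower $N$.
\end{rem}

\section{Notation and preliminary setup}

We write $X\lesssim Y$ for $X\leqslant CY$, where $C$ may depend on $n,\ell,N,F$
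but never on the time interval. An unmarked norm is the $L^2(\R^n)$ norm or the
operator norm on $L^2$. We put $D=-i\nabla$, and $\omega$ denotes both $\xi/|\xi|$
and the multiplier $D/|D|$. The function $\chi$ is a smooth radial cutoff, equal to
$1$ on the unit ball and supported in the ball of radius $2$. Let
$S_\rho=\chi(D/\rho)$ and $\dot P_\mu=S_\mu-S_{\mu/2}$ for $\mu\in2^{\mathbb Z}$.
Let $P_1=S_1$, and $P_\nu=\dot P_\nu$ for dyadic $\nu\geqslant2$. A \emph{free wave
of frequency $\mu$} is a scalar function $h=e^{\pm it|D|}h_0$ with $\widehat h_0$
supported in $\mu/2\leqslant|\eta|\leqslant2\mu$. Angles $\theta\leqslant1$ are
dyadic, except in Section \ref{blow}.

Fix constants $1\ll C_0\ll C_1$ depending on $n$. To a matrix symbol $c(x,\xi)$ we
associate the paradifferential operator
\[
 T_c=\sum_{\nu\geqslant2}(S_{\nu/C_1}c)(x,D)P_\nu .
\]
Let $|c|_m$ be the supremum of
$|\xi|^{|\beta|-m}\|\partial_\xi^\beta c\|_{W^{1,\infty}_x}$ over
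$|\xi|\geqslant\frac12$ and $|\beta|\leqslant2n$. We use the following parts of
Bony's calculus \cite{Bony,Met}.
\begin{itemize}
\item $T_c$ has order $m$, while $T_c^*-T_{c^*}$ and $[x_j,T_c]$ have order $m-1$.
Their norms are $\lesssim|c|_m$.
\item $T_cT_{c'}-T_{cc'}$ has order $m+m'-1$ and norm $\lesssim|c|_m|c'|_{m'}$.
\item If $w(\xi)$ is scalar and $\nabla w$ is a symbol of order $m'-1$, then
$[w(D),T_c]$ has order $m+m'-1$ and norm $\lesssim|c|_m$.
\end{itemize}
These operators change $|\xi|$ by a bounded factor. The bounds can thus be applied
on each dyadic shell, and powers of $|\xi|$ may be replaced by any weight satisfying
$|\partial^\beta w|\lesssim w|\xi|^{-|\beta|}$.

We also use the standard local theory for \eqref{eq} \cite[Chapter 6]{Hor}. In
particular, a solution with $\partial u\in C_tH^N$ continues for as long as
$\partial u$ stays small in $H^{N-1}$. By time reversal it suffices to consider
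$t\geqslant0$.

\section{Strichartz estimates}

For $2\leqslant q\leqslant\infty$, $2\leqslant r<\infty$ and
$\frac2q+\frac{n-1}r\leqslant\frac{n-1}2$, one has \cite{KT}
\begin{equation}\label{str}
 \|e^{\pm it|D|}\phi\|_{L^q_tL^r_x}\lesssim\|\phi\|_{\dot H^\gamma},\qquad
 \gamma=\frac n2-\frac nr-\frac1q .
\end{equation}
We need two supplements. The first concerns the gain from localizing to a sector,
which is familiar from \cite{Ta,RT,St1}. We need it with square summation over the
aperture. For a free wave $h=e^{\pm it|D|}h_0$ of frequency $\mu$, and $e$ in a
maximal $\theta/2$--separated subset of the unit sphere, put
\[
 h^{\theta,e}=\chi\Big(\frac{\pm\omega-e}{4\theta}\Big)h,\qquad
 M_\theta(t)=\max_e\|h^{\theta,e}(t)\|_{L^\infty}.
\]

\begin{lem}[Sector estimates]\label{sector}
If $n\geqslant4$, then
\[
 \|M_\theta\|_{L^\infty}\lesssim\mu^{\frac n2}\theta^{\frac{n-1}2}\|h_0\|,\qquad
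 \sum_\theta\theta^{3-n}\|M_\theta\|_{L^2}^2\lesssim\mu^{n-1}\|h_0\|^2 .
\]
\end{lem}

\begin{proof}
The first bound is Bernstein's inequality. For the second, rescale to $\mu=1$ and
apply the $TT^*$ argument to the map
$h_0\mapsto(\theta^{(3-n)/2}h^{\theta,e})$, with values in
$\ell^2_\theta L^2_t\ell^\infty_eL^\infty_x$. If $\theta'\leqslant\theta$, the
product of two sector cutoffs is adapted to a sector of aperture $\theta'$. By
stationary phase, the corresponding wave kernel is
$O(\theta'^{\,n-1}(1+\theta'^2|t-t'|)^{-(n-1)/2})$, uniformly in space and in the
sectors. Its time integral is $O(\theta'^{\,n-3})$. So the $(\theta,\theta')$ block
has norm $O((\theta'/\theta)^{(n-3)/2})$, and Schur's test applies.
\end{proof}

The second supplement replaces the false $L^2_tL^\infty_x$ estimate in three
dimensions. Given consecutive time intervals $I_1,\dots,I_K$, define the seminorm
\begin{equation}\label{star}
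 \|v\|_*^2=\sum_{k=1}^K\ \sup_{\pm,\ \|\phi\|=1}\
 \|v\,e^{\pm it|D|}\phi\|^2_{L^2(I_k\times\R^3)} .
\end{equation}

\begin{lem}[Logarithmic bilinear estimate]\label{loglem}
A free wave of frequency $\mu$ on $\R^{1+3}$ satisfies
$\|h\|_*^2\lesssim\mu^2\log(2K)\|h_0\|^2$, whatever the lengths of the intervals.
\end{lem}

\begin{proof}
The case $K=1$ is a standard bilinear estimate. For the frequencies of $\phi$ below
$10\mu$ it follows from \eqref{str} with $q=r=4$. For the others it follows from
Plancherel, Cauchy--Schwarz and the bound
\[
 \int_{|\eta|\leqslant2\mu}\delta(\tau\pm|\eta|-|\zeta-\eta|)\,d\eta\lesssim\mu^2,
 \qquad|\zeta|\geqslant8\mu .
\]
To see this bound, use $r_1=|\eta|$ and $r_2=|\zeta-\eta|$, for which
$d\eta=2\pi r_1r_2|\zeta|^{-1}dr_1dr_2$.

In general, choose signs and unit vectors $\phi_k$, and let
$\rho=\sum_k1_{I_k}|e^{\pm it|D|}\phi_k|^2$. Then $\int\rho(t,x)\,dx\leqslant1$.
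Apply the $TT^*$ argument in $L^2(\rho\,dx\,dt)$. The diagonal blocks have norm
$O(\mu^2)$ by the case $K=1$. As in the Rademacher--Menshov theorem, repeated
bisection of $\{1,\dots,K\}$ sorts the remaining blocks into $O(\log 2K)$
generations. Each generation is a direct sum of operators that couple times on
opposite sides of a single point. The kernel is $O(\mu^2|t-t'|^{-1})$, and
$\int|g|\rho\,dx\leqslant(\int|g|^2\rho\,dx)^{1/2}$. Hilbert's inequality therefore
bounds each of these operators by $O(\mu^2)$.
\end{proof}

\section{Some commutator estimates}

Part (1) of the next lemma is known from the theory of operator Lipschitz functions,
and the method comes from there; see \cite{AP}. We give the proof because we also
need the localized version (2).

\begin{lem}\label{comm}
Let $V$ be a bounded operator on $L^2$.
\begin{enumerate}
\item If $Y_1,\dots,Y_k$ are real Fourier multipliers, smooth away from $\xi=0$, then
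\[
 \|[\phi(Y),V]\|\lesssim\|\phi\|_{C^2(\R^k)}\max_j\|[Y_j,V]\| .
\]
\item Let $R=\{\sum_js_j\eta_j:|s_j|\leqslant1\}$, where $\eta_1,\dots,\eta_n$ is a
basis of $\R^n$. Let $\phi(x)$ be bounded with spectrum in $R$. Let $\Pi$ and $\Pi'$
be the Fourier projections to a closed set $\Sigma$ and to $\Sigma+3R$. Then
\[
 \|\Pi[\phi,V]\Pi\|\lesssim\|\phi\|_{L^\infty}
 \max_j\|\Pi'[\eta_j\cdot x,V]\Pi'\| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\phi$ has spectrum in $Q=[-1,1]^k$. Take a Schwartz function $\rho$
with spectrum in $Q$ and $\rho(0)=1$. With $z=y-y'$, we have
$\phi(y)-\phi(y')=\sum_jz_j\beta_j(y,y')$, where
\[
 \beta_j=\rho(z)\int_0^1\partial_j\phi(y-\tau z)\,d\tau
 -\big(\phi(y)-\phi(y')\big)\int_0^1\partial_j\rho(\tau z)\,d\tau .
\]
Apply Fourier inversion in $z$ to the first term, and to $\partial_j\rho$ in the
second. This writes $\beta_j$ as an integral, of total mass
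$O(\|\phi\|_{L^\infty})$, of products $f(y)g(y')$ in which $f,g$ are bounded by $1$
and have spectrum in $3Q$.

Now multiply the distribution kernel of $V$ by this identity. We find that
$[\phi(Y),V]$ is a sum of such integrals of the operators $f(Y)[Y_j,V]g(Y)$. Taking
$Y_j=\eta_j\cdot x$ gives (2). For (1), work on the Fourier side, rescale each
Littlewood--Paley piece of $\phi$, and use
$\sum_\nu\nu\|P_\nu\phi\|_{L^\infty}\lesssim\|\phi\|_{C^2}$.
\end{proof}

Let $\pi_e(\omega)$ be cutoffs with bounded overlap, adapted to caps of size
$O(\theta)$. Apply part (1) to $\sum_e\pm\pi_e$, regarded as a function of
$\omega/\theta$, and average over the signs. This gives
\begin{equation}\label{sq}
 \Big(\sum_e\|[\pi_e,V]\psi\|^2\Big)^{\frac12}
 \lesssim\theta^{-1}\max_j\|[\omega_j,V]\|\,\|\psi\| .
\end{equation}
The same holds for the adjoints of these commutators.

\section{The linear energy estimate}\label{linear}

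In this section $n\geqslant6$, and operators act on $L^2(\R^n;\mathbb C^\ell)$. The
letter $E$ denotes any of the $\ell^2$ matrix units. An \emph{atom} is an operator
valued function
\[
 1_{[t_*,\infty)}(t)\,E\,h(t,x)\,m(D),
\]
where $h$ is a free wave of some frequency $\mu$, the symbol $m$ is supported in
$|\xi|\geqslant C_0\mu$, and
\begin{equation}\label{atom}
 \|h_0\|\leqslant\mu^{-\frac54}\langle\mu\rangle^{-n},\qquad
 |\partial^\beta m|\leqslant|\xi|^{-|\beta|}\quad(|\beta|\leqslant2).
\end{equation}
We call $G$ \emph{$\varepsilon$--admissible} on $[0,T]$ if
$G=\int G_\alpha\,d\varrho(\alpha)+G^0$ there, where the $G_\alpha$ are atoms, the
positive measure $\varrho$ has mass at most $\varepsilon$, and
$\int_0^T\|G^0(t)\|\,dt\leqslant\varepsilon$.

\begin{thm}[Energy estimate with a small loss]\label{lin}
Let $\Lambda\geqslant2$. Let $A(t)$, $0\leqslant t\leqslant T$, be a norm continuous
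family of operators whose input and output frequencies lie in
$\frac14\leqslant|\xi|\leqslant4\Lambda$. Suppose that $\Lambda^{-1}A$ and
\begin{equation}\label{list}
 A+A^*,\qquad[\omega_j,A],\qquad[\log|D|,A],\qquad[E,A],\qquad[x_j,A]
\end{equation}
are $\varepsilon$--admissible, with $\varepsilon$ small depending only on $n,\ell$.
Then there is $g\geqslant0$ with $\int_0^Tg\lesssim\varepsilon\log\Lambda$ such that
every solution of $\partial_t\psi=(i|D|+A)\psi$ satisfies
\[
 \|\psi(t)\|\leqslant2\exp\Big(\int_{t'}^tg\Big)\|\psi(t')\|,\qquad t'\leqslant t .
\]
\end{thm}

The operators in \eqref{list} govern the changes of energy, direction, frequency,
polarization and position. We shall estimate all five together.

\subsection{The function space}

Write $\wt G(t)=e^{-it|D|}G(t)e^{it|D|}$. Fix $J=[t_0,t_1]\subset[0,T]$, and define
$W(t)$ for all real $t$ by $W'=1_J\wt AW$ and $W(t_0)=1$. To each $G$ in
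\eqref{list} we associate
\begin{equation}\label{Z}
 Z[G](t)=\int_{t_0}^t1_J\,W^\#\wt G\,W\,dt' ,
\end{equation}
where $W^\#=W^*$ for $G=A+A^*$, and $W^\#=W^{-1}$ otherwise. Then
\[
 Z[A+A^*]=W^*W-1,\qquad Z\big[[Y,A]\big]=W^{-1}YW-Y
 \quad(Y=\omega_j,\ \log|D|,\ E).
\]
Let $\bZ$ be the vector of all the functions \eqref{Z}. We measure it by
\[
 \|Z\|_{\cY}=\inf_{Z=Z_a+Z_b}\Big(\|Z_a'\|_{L^1}+\|Z_b\|_{L^\infty}
 +\sup_{\tau\neq0}|\tau|^{-\frac14}\|Z_b(\cdot+\tau)-Z_b\|_{L^2}\Big).
\]
Here the Lebesgue norms are taken in time, with values in the operator norm. Since
$\bZ(t_0)=0$, the bootstrap assumption
\begin{equation}\label{Yboot}
 \|\bZ\|_{\cY}\leqslant\tfrac14
\end{equation}
gives $\|W^*W-1\|\leqslant\frac12$, and hence $\|W^{\pm1}\|\leqslant2$.

\begin{prop}\label{atomprop}
To each atom $G_\alpha$ one can associate $f_\alpha\geqslant0$, independent of $J$,
with $\int f_\alpha\lesssim1$, such that \eqref{Yboot} implies
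\[
 \|Z[G_\alpha]\|_{\cY}\lesssim1+\log\Lambda\int_Jf_\alpha
\]
for both choices of $W^\#$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{lin}]
Integrate over the atoms, and put the contributions of the terms $G^0$ into $Z_a$.
Under \eqref{Yboot} we obtain
\[
 \|\bZ\|_{\cY}\leqslant C\varepsilon+C\log\Lambda\int_Jf,\qquad
 \int f\lesssim\varepsilon,
\]
with $f$ independent of $J$. The left side is continuous in $t_1$ and vanishes when
$t_1=t_0$. Thus \eqref{Yboot} holds whenever
$C\log\Lambda\int_Jf\leqslant\frac1{10}$. Put $g=10Cf\log\Lambda$. Any interval
$[t',t]$ is a union of at most $1+\int_{t'}^tg$ such intervals, and on each of them
$\|\psi\|$ at most doubles.
\end{proof}

\subsection{Angular decomposition}

We turn to Proposition \ref{atomprop}. Let $G=E\,h\,m(D)$ be the atom without its
time cutoff, and let $I=J\cap[t_*,\infty)$. Take a partition of unity
$\pi_e(\omega)$ adapted to the caps $|\omega-e|\leqslant\theta$, and put
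\[
 G_{\leqslant\theta}=E\sum_eh^{\theta,e}\,\pi_e\,m(D),\qquad
 G_\theta=G_{\leqslant\theta}-G_{\leqslant\theta/2}.
\]
The spectrum of $h^{\theta,e}$ lies in a centered box $R_e$, with one half-edge
$2\mu e$ and orthogonal half-edges of length $16\mu\theta$. Since $C_0$ is large, we
may insert cutoffs on the left:
\begin{equation}\label{two}
 G_{\leqslant\theta}=E\,m'(D)\sum_e\pi_e'\,h^{\theta,e}\,\pi_e\,m(D).
\end{equation}
Here $\pi'_e$ is adapted to $|\omega-e|\leqslant3\theta$, and
$m'=1-\chi(4\xi/C_0\mu)$. By almost orthogonality,
$\|G_{\leqslant\theta}(t)\|\lesssim M_\theta(t)$. As $G_{\leqslant1}=G$, it follows
that $G=\sum_\theta G_\theta$.

Set $d=\mu\theta^2$, $M^+_\theta=M_\theta+M_{\theta/2}$ and
\[
 f_\alpha=(\mu^{-\frac34}+\mu)^2\sum_\theta\theta^{-3}(M_\theta^+)^2 .
\]
Because $n\geqslant6$, Lemma \ref{sector} and \eqref{atom} give
\begin{equation}\label{Mb}
 \int f_\alpha\lesssim1,\qquad
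 \|M_\theta^+\|_{L^2}\lesssim\min(d^{\frac34},d^{\frac12}\theta^{\frac12}),\qquad
 \|M_\theta^+\|_{L^\infty}\lesssim d\,\theta^{\frac12}.
\end{equation}

The Fourier kernel of $\wt G_\theta$ from $\xi$ to $\xi+\eta$ oscillates in time with
frequency $|\xi|\pm|\eta|-|\xi+\eta|$. It vanishes unless
$|\omega\mp\eta/|\eta||\geqslant\frac32\theta$. From the identity
\[
 |\xi+\eta|^2-(|\xi|\pm|\eta|)^2=\mp|\xi||\eta|\,\big|\omega\mp\eta/|\eta|\big|^2
\]
we see that this frequency exceeds $d/4$ in absolute value. Choose a Schwartz function
$k$ with $\int k=1$ and spectrum in $[-\frac14,\frac14]$, and put $k_d(t)=d\,k(dt)$.
Then
\begin{equation}\label{gap}
 k_d*\wt G_\theta=0 .
\end{equation}

To use this cancellation we must move $W$ in time while $\wt G_\theta$ stays fixed.
For $t=t'+\tau$, put
\[
 \mathcal E_\theta(t',\tau)=W^\#(t)\wt G_\theta(t')W(t)
 -W^\#(t')\wt G_\theta(t')W(t').
\]
We shall prove the following two estimates:
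\begin{align}
 \int_J\|\mathcal E_\theta\|\,dt'&\lesssim\langle\mu\rangle(1+d|\tau|)
 \big(\theta^{-1}|\tau|+\theta^{-2}|\tau|^{\frac12}\big)^{\frac12}
 \|M^+_\theta\|_{L^2(J)},\label{EA}\\
 \int_J\|\mathcal E_\theta\|\,dt'&\lesssim
 \Lambda^2|\tau|^{\frac12}\|M^+_\theta\|_{L^2}.\label{EB}
\end{align}

\begin{proof}[Proof of Proposition \ref{atomprop}]
Let $Q_\theta=1_IW^\#\wt G_\theta W$ and
$\kappa_d(t)=1_{t>0}-\int_{-\infty}^tk_d$. Then
$Q_\theta=k_d*Q_\theta+(\kappa_d*Q_\theta)'$. So we may take
\[
 Z_b=\sum_\theta\kappa_d*Q_\theta,\qquad Z_a'=\sum_\theta k_d*Q_\theta .
\]
We have $\|\kappa_d\|_{L^1}\lesssim d^{-1}$ and
$\|\kappa_d(\cdot+\tau)-\kappa_d\|_{L^1}\lesssim\min(|\tau|,d^{-1})$. Hence
\eqref{Mb} gives $\|Z_b\|_{L^\infty}\lesssim\sum_\theta\theta^{1/2}\lesssim1$ and
\[
 \|Z_b(\cdot+\tau)-Z_b\|_{L^2}\lesssim
 \sum_\theta\min(|\tau|,d^{-1})\,d^{\frac34}\lesssim|\tau|^{\frac14}.
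\]

For $Z_a$ we write
\[
 k_d*Q_\theta(t)=W^\#(t)\,\big(k_d*(1_I\wt G_\theta)\big)(t)\,W(t)
 -\int_Ik_d(t-t')\,\mathcal E_\theta(t',t-t')\,dt' .
\]
By \eqref{gap}, in the first term we may replace $1_I(t')$ by $1_I(t')-1_I(t)$. Its
$L^1$ norm is then
$\lesssim d^{-1}\|M^+_\theta\|_{L^\infty}\lesssim\theta^{1/2}$, which is summable.

When $\theta\leqslant\Lambda^{-4}$, the second term has $L^1$ norm
$\lesssim\Lambda^2\theta^{1/2}$, by \eqref{EB} and \eqref{Mb}. These bounds sum to
$O(1)$. For each of the remaining $O(\log\Lambda)$ angles, \eqref{EA} bounds the
$L^1$ norm by
\[
 C(\mu^{-\frac12}+\mu)\,\theta^{-\frac32}\|M_\theta^+\|_{L^2(J)} .
\]
By Cauchy--Schwarz, these sum to $O((\log\Lambda\int_Jf_\alpha)^{1/2})$.
\end{proof}

\subsection{The two commutator estimates}

Put $V=W(t)W(t')^{-1}$. Using $V^*GV-G=V^*[G,V]+(V^*V-1)G$ in the case $W^\#=W^*$,
we have in both cases
\begin{equation}\label{red}
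 \|\mathcal E_\theta\|\lesssim\|[\wt G_\theta(t'),V]\|+M^+_\theta(t')\|V^*V-1\| .
\end{equation}

\begin{proof}[Proof of estimate \eqref{EB}]
By \eqref{red}, $\|\mathcal E_\theta\|\lesssim M^+_\theta(t')\|V-1\|$. We may assume
$\tau>0$ when estimating $\|V-1\|$, since $V$ and $V^{-1}$ are bounded.

Represent $\Lambda^{-1}A$ by atoms with waves $h_\alpha$, and put
$g_0=\int\|h_\alpha\|^2_{L^{n-1}_x}d\varrho+\|G^0\|$. By \eqref{str} and
\eqref{atom} we have $\int g_0\lesssim1$, since
$\frac54<\frac{n-1}2-\frac n{n-1}<n$. Use H\"older's inequality, and \eqref{str} with
$q=2$ and $r=\frac{2(n-1)}{n-3}$, for which $0<\gamma\leqslant1$. For every fixed
$\psi$ this yields
\[
 \int_{t'}^t1_J\|\wt A(s)\psi\|\,ds\leqslant\beta\|\psi\|,\qquad
 \beta=C\Lambda^2\Big(\int_{t'}^tg_0\Big)^{\frac12}.
\]
By Duhamel's formula and Minkowski's inequality, the quantity
\[
 L=\int_{t'}^t1_J\|\wt A(s)W(s)W(t')^{-1}\psi\|\,ds
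\]
obeys $L\leqslant\beta\|\psi\|+\beta L$. So $\|V-1\|\leqslant2\beta$ if
$\beta\leqslant\frac12$. As $V$ is bounded, $\|V-1\|\lesssim\beta$ in all cases.
Finally $\int\beta^2dt'\lesssim\Lambda^4|\tau|$, and \eqref{EB} follows by
Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of estimate \eqref{EA}]
For $r$ between $t'$ and $t$, put
\[
 \delta(r)=\|\bZ(t)-\bZ(t')\|+\|\bZ(r)-\bZ(t')\|,\qquad
 y^2=\frac1{\theta^2\tau}\int_{t'}^t\delta(r)^2dr .
\]
For $Y=\omega_j,\log|D|,E$ we have
\[
 [Y,V]=W(t)\Big(W^{-1}YW\Big|_{t'}^{t}\Big)W(t')^{-1}.
\]
So these commutators are $O(\theta y)$, and likewise $V^*V-1=O(\theta y)$.

Expand $[\wt G_{\leqslant\theta}(t'),V]$ by applying the Leibniz rule to
\eqref{two}. The symbols $m,m'$ are bounded in $C^2$ as functions of
$(\omega,\log|\xi|)$. By Lemma \ref{comm}(1), \eqref{sq} and almost orthogonality,
the terms in which the commutator falls on $E$, $m$, $m'$, $\pi_e$ or $\pi_e'$
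contribute $O(yM_\theta(t'))$.

When it falls on $h^{\theta,e}$, we apply Lemma \ref{comm}(2) to
$e^{it'|D|}Ve^{-it'|D|}$, with $R=R_e$ and
$\Sigma=\{|\xi|\geqslant C_0\mu/4,\ |\omega-e|\leqslant3\theta\}$. On $\Sigma+3R_e$
we have $|\omega-e|\lesssim\theta$. Since $e^{-ir|D|}xe^{ir|D|}=x-r\omega$, this term
is bounded by a constant times
\begin{equation}\label{pos}
 M_\theta(t')\max_{e,j}\big\|\Pi'[\eta_j\cdot(x-t'\omega),V]\Pi'\big\| .
\end{equation}
Let $\Omega=W^{-1}\omega W$ and $X=Z[[x,A]]$. The derivative in $r$ of
$W(r)^{-1}(x-t'\omega)W(r)$ is $X'(r)+(r-t')\Omega'(r)$. Integrating by parts,
\begin{equation}\label{posid}
 [x-t'\omega,V]=W(t)\Big(X(t)-X(t')
 +\int_{t'}^t\big(\Omega(t)-\Omega(r)\big)dr\Big)W(t')^{-1}.
\end{equation}

For the short edges of $R_e$, the integrand contributes $O(\mu\theta\delta(r))$. For
the long edge we use $\sum_j\Omega_j^2=1$, which gives
$e\cdot\Omega=1-\frac12\sum_j(\Omega_j-e_j)^2$. With
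$B_j=\Omega_j(r)-\Omega_j(t')$ it follows that
\[
 e\cdot\big(\Omega(r)-\Omega(t')\big)=-\frac12\sum_j
 \Big((\Omega_j(r)-e_j)B_j+B_j(\Omega_j(t')-e_j)\Big).
\]
The projections on the two sides of \eqref{pos} now give
\[
 \|(\Omega_j(t')-e_j)W(t')^{-1}\Pi'\|\lesssim\theta,\qquad
 \|\Pi'W(t)(\Omega_j(r)-e_j)\|\lesssim\theta+\delta(r).
\]
In the second bound we compared $\Omega_j(r)$ with $\Omega_j(t)$. Use the same
identity with $r=t$ and subtract. We find that for the long edge the integrand in
\eqref{posid} contributes $O(\mu\theta\delta(r)+\mu\delta(r)^2)$.

Hence \eqref{pos} is $\lesssim M_\theta(t')(\mu y+d|\tau|(y+y^2))$. The same argument
applies to $G_{\leqslant\theta/2}$. When $y\geqslant1$ we use instead the trivial
bound $\|\mathcal E_\theta\|\lesssim M^+_\theta(t')$. Altogether,
\[
 \|\mathcal E_\theta\|\lesssim\langle\mu\rangle(1+d|\tau|)\,
 M^+_\theta(t')\min(1,y).
\]

Finally, split $\bZ=\bZ_a+\bZ_b$ according to \eqref{Yboot}. The contribution of
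$\bZ_a$ to $\min(1,y^2)$ is $O(\theta^{-1}|\int_{t'}^t\|\bZ_a'\|\,dr|)$, because
$\min(1,z^2)\leqslant z$. For $\bZ_b$ we use the $L^2$ bound on its increments. This
gives
\[
 \int\min(1,y^2)\,dt'\lesssim\theta^{-1}|\tau|+\theta^{-2}|\tau|^{\frac12},
\]
and \eqref{EA} follows by Cauchy--Schwarz.
\end{proof}

\section{Frequency decomposition of the nonlinearity}

We treat Theorems \ref{T1} and \ref{T2} together. Let $p=2$ for the first. For the
second, let $p=3$ and drop the entry $u$ from $U$. Put
\[
 s=\lfloor N/2\rfloor+1,\qquad\cS(t)=\|U(t)\|_{W^{s,2p}}.
\]
We assume on an interval $[0,T]$ that
\begin{equation}\label{boot}
 \|\partial u\|_{L^\infty H^{N-1}}+\|\cS\|_{L^p}\leqslant\epsilon_1,
\end{equation}
where $\epsilon\leqslant\epsilon_1\ll1$. The Sobolev and Moser inequalities give
\begin{equation}\label{moser}
 \|U\|_{W^{5,\infty}}\lesssim\cS\lesssim\epsilon_1,\qquad
 \|\Box u\|_{H^s}\lesssim\cS^p .
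\end{equation}
The next two sections prove the following bound.

\begin{prop}[Dyadic energy bound]\label{energy}
Under \eqref{boot}, for dyadic $\lambda\geqslant2$,
\[
 \|P_\lambda\partial u\|_{L^\infty L^2}\lesssim
 \lambda^{C\epsilon_1-N}(\epsilon+\epsilon_1^2).
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
For $\lambda=1$ the same bound follows from \eqref{moser}. We may assume
$C\epsilon_1\leqslant\frac12$, and then
$\|\partial u\|_{L^\infty H^{N-1}}\lesssim\epsilon+\epsilon_1^2$.

To recover $\cS$ we subdivide time according to the frequency, in the spirit of
\cite{BC}. On any interval $I\subset[0,T]$, estimate \eqref{str} gives
\[
 \|P_\lambda U\|_{L^p(I;L^{2p})}\lesssim\lambda^n\big(
 \|P_\lambda\partial u\|_{L^\infty L^2}+\|P_\lambda\Box u\|_{L^1(I;L^2)}\big).
\]
For the low frequencies of $u$ itself, when $p=2$, this uses
$\gamma=\frac{n-2}4\geqslant1$. Divide $[0,T]$ into $K=\lambda^{2n+2}$ intervals on
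each of which $\int\cS^p\leqslant\epsilon_1^p/K$, and sum in $\ell^p$. Since
$N\geqslant s+2n+3$, we get
\[
 \|P_\lambda U\|_{L^pL^{2p}}\lesssim\lambda^n
 \big(K^{\frac12}\lambda^{1-N}+K^{-\frac12}\lambda^{-s}\big)(\epsilon+\epsilon_1^2)
 \lesssim\lambda^{-s-1}(\epsilon+\epsilon_1^2).
\]
So the left side of \eqref{boot} is at most $C(\epsilon+\epsilon_1^2)$. Take
$\epsilon_1=4C\epsilon$. For small $\epsilon$, continuity and the local theory give a
global solution satisfying \eqref{boot}.

By \eqref{moser}, $\Box u\in L^1H^s$, so \eqref{scat} holds in $H^s$. The uniform
bound of Proposition \ref{energy} upgrades this to $H^{N-1}$.
\end{proof}

The loss in Proposition \ref{energy} is affordable because the remainder in the
paralinearization of $F$ is almost twice as smooth as $U$.

\begin{lem}\label{para}
One has $F(U)=T_{F'(U)}U+R$ with $\|R\|_{H^N}\lesssim\cS^p$.
\end{lem}

\begin{proof}
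Meyer's telescoping argument gives $R=F(S_1U)+\sum_{\nu\geqslant2}r_\nu P_\nu U$,
where
\[
 r_\nu=\int_0^1F'(S_{\nu/2}U+\tau P_\nu U)\,d\tau-S_{\nu/C_1}F'(U).
\]
The first term of $R$ is controlled by the Moser inequality. Let $q=2p/(p-1)$. We
claim that
\[
 \|r_\nu\|_{W^{k,q}}\lesssim\nu^{k-s}\cS^{p-1},\qquad0\leqslant k\leqslant N .
\]
For $k=0$, compare both terms of $r_\nu$ with $F'(U)$, which is $O(\cS^{p-1})$ in
$W^{s,q}$. For $k=N$, estimate them separately by the Moser and Bernstein
inequalities. The other cases follow by interpolation. Thus
$\|r_\nu P_\nu U\|_{H^N}\lesssim\nu^{N-2s}\cS^p$, which is summable.
\end{proof}

\section{Energy estimates I. Quadratic equations}

We prove Proposition \ref{energy} for $p=2$ by reducing it to Theorem \ref{lin}. Fix
$\lambda$, and put
\[
 \Lambda=\lambda^2,\qquad
 w(\xi)=\langle\xi\rangle^N\langle\xi/\lambda\rangle^{-N},\qquad
 \Psi_\pm=\partial_tu\pm i|D|u .
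\]
All bounds below are uniform in $\lambda$. We have
\[
 \|w(D)T_{F'(U)}(1-S_\Lambda)U\|\lesssim\lambda^N\Lambda^{-s}\cS^2\leqslant\cS^2 .
\]
Hence Lemma \ref{para} shows that $\Psi=(\Psi_+,\Psi_-)$ solves
\begin{equation}\label{first}
 \partial_t\Psi=(i\sigma|D|+T_\ba)\Psi+R_1,\qquad\|w(D)R_1\|\lesssim\cS^2,
\end{equation}
where $\sigma=\operatorname{diag}(1,-1)$. The symbol $\ba(U,\xi)$ has order one, and
it vanishes for $U=0$ and for $|\xi|\geqslant2\Lambda$.

Because the principal part of \eqref{eq} is scalar, the principal symbol $\ba_1$ is
$i|\xi|$ times a small real $2\times2$ matrix, tensored with the identity of
$\mathbb C^\ell$. Real matrices near $\sigma$ can be diagonalized smoothly over the
reals. So there are symbols $\bs$ and $\bp$, of orders $0$ and $1$, with
\begin{equation}\label{diag}
 (1+\bs)(i\sigma|\xi|+\ba_1)=(i\sigma|\xi|+\bp)(1+\bs).
\end{equation}
Here $\bp$ is block diagonal with purely imaginary scalar blocks. Both symbols vanish
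for $U=0$ and for $|\xi|\geqslant2\Lambda$.

\subsection{Operators that are linear in the solution}

Put $h_\pm=|D|^{-1}\Psi_\pm$. Then $\overline{h_\pm}=h_\mp$ and
\begin{equation}\label{heq}
 \partial_th_\pm=\pm i|D|h_\pm+|D|^{-1}F .
\end{equation}
Let $\cL^m$ consist of the finite sums of operators whose Fourier kernel from $\xi$
to $\xi+\eta$ is $b(\eta,\xi)\widehat h(t,\eta)$. Here $h$ is a component of $h_+$ or
$h_-$. The matrix $b$ is supported in $|\xi|\geqslant\frac12$,
$|\eta|\leqslant8|\xi|/C_1$, and satisfies
\[
 |\partial_\eta^\alpha\partial_\xi^\beta b|\lesssim
 \langle\eta\rangle^3|\eta|^{-|\alpha|}|\xi|^{m-|\beta|}.
\]

\begin{lem}\label{Ladm}
An element of $\cL^m$ has order $m$ and norm $O(\cS(t))$. If $h$ is replaced by a
component of $|D|^{-1}F$, the norm is $O(\cS(t)^2)$. Elements of $\cL^0$ are
$O(\epsilon_1)$--admissible.
\end{lem}

\begin{proof}
On $|\eta|\sim\mu$, expand $b$ in a Fourier series in $\eta/\mu$. This writes the
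operator as $\sum_{\mu,k}(\dot P_\mu h)(x+ck/\mu)\,m_{\mu,k}(D)$, with
$k\in\mathbb Z^n$. The symbols $m_{\mu,k}$ have order $m$ and size
$O(\langle\mu\rangle^3\langle k\rangle^{-n-1})$, and they are supported in
$|\xi|\geqslant C_0\mu$. The norm bounds follow from \eqref{moser} and
\[
 \|\dot P_\mu h\|_{L^\infty}\lesssim\mu^{\frac n4-1}\|\dot P_\mu\partial u\|_{L^4},
 \qquad
 \|\dot P_\mu|D|^{-1}F\|_{L^\infty}\lesssim\mu^{\frac n2-1}\|\dot P_\mu F\| .
\]
When $m=0$, Duhamel's formula for \eqref{heq} turns the sum into a superposition of
atoms. Its total mass is
\[
 \lesssim\sum_\mu\mu^{\frac14}\langle\mu\rangle^{n+3}
 \big(\|\dot P_\mu\Psi(0)\|+\|\dot P_\mu F\|_{L^1L^2}\big)\lesssim\epsilon_1 .
 \qedhere
\]
\end{proof}

\subsection{Reduction to half waves}

Call an operator \emph{negligible} if it has order zero and norm $O(\cS(t)^2)$. Split
each of $\ba,\bs,\bp$ into its part linear in $U$ and a remainder, whose seminorms
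are $O(\cS^2)$. Since $U$ is obtained from $h_\pm$ by multipliers of degrees $0,1,2$,
the linear parts define elements of the classes $\cL^m$ with one factor
$\langle\eta\rangle$ to spare. That factor pays for one time derivative. Alternatively
it pays for one difference between the values of a symbol at $\xi+\eta$ and at $\xi$,
which lowers the order by one.

First consider $\Psi_1=(1+T_\bs)\Psi$. It solves
\[
 \partial_t\Psi_1=(i\sigma|D|+T_\bp)\Psi_1+\mathcal R\Psi+(1+T_\bs)R_1,
\]
where
\[
 \mathcal R=T_{\partial_t\bs}+[T_\bs,i\sigma|D|]+T_\ba-T_\bp+T_\bs T_\ba-T_\bp T_\bs .
\]
By \eqref{diag}, the symbols of order one cancel, both in the linear part of
$\mathcal R$ and in the rest. By \eqref{heq} and the symbolic calculus,
$\mathcal R$ is an element of $\cL^0$ plus a negligible operator. Replacing
$\mathcal R\Psi$ by $\mathcal R\Psi_1$ costs another negligible term.

Next let $\Psi_2=w(D)\Psi_1$. Conjugation by $w(D)$ preserves $\cL^0$, and it changes
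$T_\bp$ by an element of $\cL^0$ plus a negligible operator. So, up to negligible
terms, the generator for $\Psi_2$ is $i\sigma|D|+T_\bp+G$ with $G\in\cL^0$.

It remains to remove the off-diagonal blocks $G^{\rm off}$ of $G$. Let $\sigma_1$ and
$\sigma_2=-\sigma_1$ be their input and output signs. Divide their symbols by
\[
 -i\big(\pm|\eta|+\sigma_1|\xi|-\sigma_2|\xi+\eta|\big),
\]
which has size $|\xi|$; the first sign is that of $h_\pm$. This gives
$B\in\cL^{-1}$ such that $\partial_tB+[B,i\sigma|D|]+G^{\rm off}$ is negligible, by
\eqref{heq} and Lemma \ref{Ladm}. The products of $B$ with $T_\bp$ and with $G$ are
negligible as well. Thus $\Phi=(1+B)\Psi_2$ satisfies $\|\Phi\|\sim\|w(D)\Psi\|$ and
\begin{equation}\label{Phi}
 \|\partial_t\Phi-(i\sigma|D|+A)\Phi\|\lesssim\cS^2\|\Phi\|+\cS^2,\qquad
 A=T_\bp+G^{\rm diag}.
\end{equation}

Each block of $A$ satisfies the hypotheses of Theorem \ref{lin} with
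$\varepsilon\lesssim\epsilon_1$. The frequency condition holds by construction. The
block of $\bp$ is imaginary, so the terms of order one cancel in $A+A^*$. It is
scalar, so it commutes with $E$. The other commutators in \eqref{list} gain one order.
Therefore $\Lambda^{-1}A$ and all the operators \eqref{list} are sums of an element of
$\cL^0$ and a negligible operator, and Lemma \ref{Ladm} applies. For the lower block
we take complex conjugates, which preserves the class of atoms.

Theorem \ref{lin}, Duhamel's formula and Gronwall's inequality now give
\[
 \|\Phi(t)\|\lesssim\Lambda^{C\epsilon_1}(\epsilon+\epsilon_1^2).
\]
Since $w\sim\lambda^N$ for $|\xi|\sim\lambda$, this proves Proposition \ref{energy}
for $p=2$.\qed

\section{Energy estimates II. Cubic equations}

Now let $n=p=3$. Define
\[
 \cM^2=\langle x\rangle^{-4}*\sum_{|\beta|\leqslant4}|\nabla^\beta\partial u|^2 .
\]
Then $\cM(x)\lesssim\langle x-y\rangle^2\cM(y)$. The local Sobolev inequality and the
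equation give $|U|+|\partial U|\lesssim\cM$. So every entry $c$ of $F'(U)$ satisfies
$|c|+|\partial c|\lesssim\cM^2$. For $\nu'\sim\nu$ it follows that
\[
 |S_{\nu'/C_1}c(y)-c(x)|\lesssim\nu^{-1}\langle\nu(x-y)\rangle^5\cM(x)^2 .
\]

Apply $P_\nu$ to the equation in Lemma \ref{para}, and use this bound under the
convolution integral. Writing $u_\nu=P_\nu u$, and $c^{j\alpha}$ for the symmetric
matrices of the principal part, we obtain
\[
 \Box u_\nu-c^{j\alpha}\partial_j\partial_\alpha u_\nu=\cM f_\nu+R_\nu,
\]
where
\[
 \|f_\nu\|\lesssim\sum_{\nu'\sim\nu}\|\cM\partial u_{\nu'}\|,\qquad
 \sum_\nu\nu^{2N}\|R_\nu\|^2\lesssim\cS^6 .
\]
For $\nu\leqslant2$ the whole right side is simply put into $R_\nu$. The energy
$E_\nu=\int(|\partial u_\nu|^2+c^{jk}\partial_ju_\nu\cdot\partial_ku_\nu)\,dx$ is
comparable to $\|\partial u_\nu\|^2$. Put
\[
 w_\nu=\min(\nu,\lambda)^N,\qquad
 \mathcal E=\epsilon_1^6+\sum_\nu w_\nu^2E_\nu .
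\]
Multiply the equation by $\partial_tu_\nu$ and integrate by parts. Since
$\mathcal E^{1/2}\leqslant\epsilon_1^{-3}\mathcal E$, this gives
\begin{equation}\label{cub}
 \mathcal E'\lesssim\sum_\nu w_\nu^2\|\cM\partial u_\nu\|^2
 +\epsilon_1^{-3}\cS^3\mathcal E .
\end{equation}

Divide $[0,T]$ into $K=\lambda^N$ intervals $I_k=[t_k,t_{k+1}]$ with
$\int_{I_k}\cS^3\leqslant\epsilon_1^3/K$. Let $\beta_k^2$ be the $k$th term of
$\|\cM\|_*^2$ in \eqref{star}. That seminorm is invariant under spatial translations,
and does not increase under time cutoffs. Lemma \ref{loglem}, Duhamel's formula and
\eqref{moser} therefore give
\[
 \sum_k\beta_k^2\lesssim\epsilon_1^2\log(2K).
\]
On the other hand, $\lambda^N\|\Box u\|_{L^1(I_k;L^2)}\lesssim\epsilon_1^3$. So
Duhamel's formula from time $t_k$ shows that the first term on the right of
\eqref{cub} has integral $O(\beta_k^2\mathcal E(t_k))$ over $I_k$. Hence
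\[
 \sup_{I_k}\mathcal E\leqslant e^{C/K}(1+C\beta_k^2)\,\mathcal E(t_k).
\]
Multiplying these bounds gives
$\mathcal E\lesssim\lambda^{C\epsilon_1^2}(\epsilon^2+\epsilon_1^6)$. This proves
Proposition \ref{energy} for $p=3$.\qed

\section{Blow-up}\label{blow}

We prove Theorem \ref{T3}. Use the coordinates $q=t-x_1$, $v=\frac12(t+x_1)$ and
$y=(x_2,\dots,x_n)$, in which $\Box=2\partial_q\partial_v-\Delta_y$. If the
$v$--spectrum of $f(v,y)$ is compact and avoids zero, then
\[
 \mathcal Pf=\exp\big(\tfrac q2\partial_v^{-1}\Delta_y\big)f
\]
solves $\Box\mathcal Pf=0$ and equals $f$ on $q=0$.

Each example contains a real linear equation $Pz=0$ whose coefficients are determined
by the other unknowns. We shall make $z$ arbitrarily large from arbitrarily small data.
The substitution $z=\arctan\tilde z$, made in each component, produces a system
\eqref{eq} with the same principal part. Its solution becomes unbounded when a
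component of $z$ reaches $\pm\pi/2$.

\subsection{Reduction to geometric optics}

We use Lax's expansion \cite{Lax}. There will be parameters $T,\Gamma\to\infty$ with
$\log T=o(\Gamma)$, and a frequency $\lambda=e^{\kappa\Gamma}$. The data of the other
unknowns will tend to zero in every Sobolev space. We shall arrange the following, with
$c,C>0$ independent of $\kappa$ and $J$.
\begin{itemize}
\item[(a)] The energy estimate for $P$ on $[0,T]$ has constant at most $e^{C\Gamma}$.
\item[(b)] For each $J$ and all large $\Gamma$ there is a complex function $z_J$, with
compactly supported data of size $O(\lambda^{N+1})$ in $H^{N+1}\times H^N$, such that
$\|Pz_J\|_{L^1([0,T];L^2)}\leqslant\lambda^{-J}e^{C\Gamma}$.
\item[(c)] One has $|z_J(T)|\geqslant e^{c\Gamma}$ on a ball of radius $e^{-C\Gamma}$.
\end{itemize}
This suffices. Take $\kappa=c/(4N+4)$, and then $J$ large. By (a) and (b), the exact
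solution with the data of $z_J$ differs from $z_J$ by at most
$T\lambda^{-J}e^{2C\Gamma}$ in $L^2$. By (c), it reaches $\frac12e^{c\Gamma}$ in
absolute value. Multiply its real or imaginary part by $e^{-c\Gamma/2}$. The data then
tend to zero and the supremum tends to infinity.

\subsection{Scalar principal part}

Put $H=a_1a_2$ and $\Box_H=\Box+\partial_q(H\partial_q\,\cdot\,)$. The system is
\begin{equation}\label{ex}
 \Box_Ha_i=\partial_q(Ha_i'),\qquad\Box_Ha_i'=0,\qquad\Box_Hb=0,\qquad
 \Box_Hz=2b\,\partial_qz,
\end{equation}
where $i=1,2$. The waves $a_i$ bend a ray, and $b$ amplifies $z$ along it. The
auxiliary unknowns $a_i'$ keep the $a_i$ very close to free waves.

Let $\theta\to0$, $K=\lceil\log^6(1/\theta)\rceil$ and $\Gamma=K^{1/3}$. We use a fixed
solution of $\Box B=0$ of the form
\[
 B(q,v,y)=\operatorname{Re}\int e^{i(\xi q+\zeta\cdot y+|\zeta|^2v/2\xi)}
 \beta(\xi,\zeta)\,d\xi\,d\zeta,\qquad\beta\in C_c^\infty(\{\xi>0\}).
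\]
By Plancherel, the solution $B(q,\theta^2v,\theta y)$ has data of size
$O(\theta^{-(n-1)/2}\|\beta\|_{L^2})$ in every Sobolev space. We treat $n=5$ first.

\medskip\noindent\emph{The amplifying wave.}
Let $\Upsilon(v)=\operatorname{dist}(v,2\mathbb Z)e_1$, where $e_1$ is the first unit
vector in the $y$ variables. We can choose $\beta$ so that
\begin{equation}\label{zig}
 \int_\R B\big(v/2,v,\Upsilon(v)\big)\,dv=1 .
\end{equation}
Indeed, put $\Theta=\xi+|\zeta|^2/\xi$, and expand
$e^{i\zeta\cdot\Upsilon(v)}=\sum_kc_k(\zeta_1)e^{-i\pi kv}$. The integral equals
$2\pi\operatorname{Re}\sum_k\int\beta\,c_k\,\delta(\Theta/2-\pi k)$. Since
$c_1'(0)\neq0$, it suffices to support $\beta$ near a point where $\Theta=2\pi$ and
$\zeta_1$ is small and nonzero.

Put $T=2K\theta^{-2}$ and
\[
 B_K=\sum_{j=0}^{K-1}B(q-j,v-2j,y),\qquad
 b^0=\Gamma K^{-1}\theta^2B_K(q,\theta^2v,\theta y).
\]
The amplitude $\beta\sum_je^{-ij\Theta}$ of $B_K$ has $L^2$ norm $O(K^{1/2})$, because
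$\nabla\Theta\ne0$. So the data of $b^0$ are $O(K^{-1/6})$. Since $B$ and its
derivatives decay like $|t|^{-2}$, the derivatives of $B_K$ are bounded uniformly in
$K$, and those of $b^0$ are $O(\Gamma/T)$. Consider the broken null line
\[
 \bar q(v)=\theta^2v/2,\qquad\bar y(v)=\theta^{-1}\Upsilon(\theta^2v).
\]
By \eqref{zig}, the integral of $b^0$ along it over $0\leqslant v\leqslant T$ is
$(1+o(1))\Gamma$.

\medskip\noindent\emph{The metric.}
The corners of the line are at $v_j=j\theta^{-2}$, $y_j=\bar y(v_j)$, for $0<j<2K$.
Take a real function $\alpha$ with $\widehat\alpha\in C_c^\infty(\R\setminus0)$ and
$\int\alpha^2=1$. With $\rho=\theta^{-1/1000}$, put
\begin{align*}
 a_1^0&=\theta^{\frac12}\,\mathcal P\sum_j\alpha(v-v_j)\,
 \chi\Big(\frac{y-y_j}\rho\Big),\\
 a_2^0&=4\theta^{\frac12}\,\mathcal P\sum_j(-1)^j\alpha(v-v_j)\,
 e_1\cdot(y-y_j)\,\chi\Big(\frac{y-y_j}\rho\Big).
\end{align*}
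These have Schwartz data of size $O(K\rho^3\theta^{1/2})=O(\delta)$ in every Sobolev
space, where $\delta=\theta^{0.49}$. Give $a,a',b$ the data of
$a^0,\partial_qa^0,b^0$.

For the moment, write $f=\mathcal O(\eta)$ if
$\|\partial f\|_{L^\infty L^2}+\|f\|_{L^2L^5}\lesssim\eta$, and likewise for any fixed
number of derivatives of $f$. The system for $(a,a')$ is cubic. So the usual energy
inequality and \eqref{str} give a global solution with $a,a'=\mathcal O(\delta)$. Its
differences from $a^0,\partial_qa^0$ are $\mathcal O(\delta^3)$. As
$\Box a=\partial_q(H(a'-\partial_qa))$, we then get $a-a^0=\mathcal O(\delta^5)$.
Consequently
\begin{equation}\label{Herr}
 \|\partial^k(H-a_1^0a_2^0)\|_{L^1L^\infty}\lesssim\delta^6,\qquad
 \|\partial^kH\|_{L^1(L^{5/2}\cap L^\infty)}\lesssim\delta^2 .
\end{equation}
Also $\Box_H(b-b^0)=-\partial_q(H\partial_qb^0)$, and the derivatives of $b^0$ are
$O(\theta^{8/5})$ in $L^\infty L^{10}$. Hence $b-b^0=\mathcal O(\theta^{5/2})$. Since
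$T\theta^{5/2}\to0$, our pointwise and integral bounds for $b^0$ also hold for $b$.
This and \eqref{Herr} prove (a) for $P=\Box_H-2b\,\partial_q$.

Now restrict to the region $|q|\leqslant2K$, $|y-\bar y(v)|\leqslant3$,
$-1\leqslant v\leqslant T+1$. Expand $\mathcal P$ in powers of $q$ to order $l$. The
remainder is $O(K^{l+1}\rho^{1-2l})$. In the $j$th summand, the terms of positive order
vanish when $|y-y_j|\leqslant\rho$. Elsewhere $|v-v_j|\geqslant\rho$, and all terms are
smaller than any power of $\theta$. Products of different summands are equally small.
Using \eqref{Herr} and $|t-v|\leqslant K$, we conclude that in this region
\begin{equation}\label{prism}
 H=4\theta\sum_j(-1)^j\alpha(v-v_j)^2\,e_1\cdot(y-y_j)+H_1,\qquad
 \int\sup_{q,y}|\partial^kH_1|\,dv\lesssim\theta^{2.9}.
\end{equation}
The main term is linear in $y$, so it deflects rays without focusing them.

\medskip\noindent\emph{The beam.}
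We solve the eikonal equation
$2\varphi_q\varphi_v-|\varphi_y|^2+H\varphi_q^2=0$, with
$\varphi=q-\theta e_1\cdot y$ on $v=0$. The function $\varphi$ is constant along the
characteristics
\[
 \frac{dy}{dv}=\mathsf p,\qquad
 \frac{d\mathsf p}{dv}=\tfrac12(H_y+H_q\mathsf p),\qquad
 \frac{dq}{dv}=\tfrac12(|\mathsf p|^2+H).
\]
We start them with $\mathsf p=\theta e_1$ from points $(q_0,y_0)$ in the unit ball. By
\eqref{prism},
\[
 \mathsf p(v)=\theta e_1+2\theta e_1\sum_j(-1)^j\int_0^v\alpha(v'-v_j)^2dv'
 +O(\theta^{2.9}).
\]
The main term is independent of $(q_0,y_0)$. It differs from $\bar y'$ by
$O(K\theta)$ in $L^1_v$. Integrating once more, a continuity argument gives
\[
 (q,y)(v)=(q_0,y_0)+(\bar q(v),\bar y(v))+O(\theta^{1/2}).
\]
Differentiating the integral equations gives the same error bound in every $C^k$ norm
in $(q_0,y_0)$. So there are no caustics. On the tube of these rays, the derivatives of
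$\varphi$ are bounded, and $\varphi_q$ and the Jacobian $\mathcal J$ are $1+o(1)$.

In the coordinates $(v,q_0,y_0)$ we have
$P(e^{i\lambda\varphi}\mathcal A)=e^{i\lambda\varphi}(i\lambda\mathcal D\mathcal A
+P\mathcal A)$, where
\[
 \mathcal D=2\varphi_q\Big(\frac d{dv}-b\Big)
 +\mathcal J^{-1}\frac{d(\mathcal J\varphi_q)}{dv}.
\]
Take
\[
 \mathcal A_0=\chi\big((q_0,y_0)/r_0\big)(\mathcal J\varphi_q)^{-\frac12}
 \exp\int_0^vb ,
\]
and solve $\mathcal D\mathcal A_{j+1}=-P\mathcal A_j$ with $\mathcal A_{j+1}=0$ on
$v=0$. By induction, each $\mathcal A_j$ is $\exp\int_0^vb$ times a function whose
derivatives are bounded by powers of $T$. Since $T=\lambda^{o(1)}$, the function
\[
 z_J=e^{i\lambda\varphi}\sum_{j=0}^J(i\lambda)^{-j}\mathcal A_j
\]
satisfies (b). When $t=T$ we have $v=T-O(K)$ on the tube, and
$\int_0^vb\geqslant(1-Cr_0-o(1))\Gamma$. So (c) holds if $r_0$ is a small constant.

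\medskip\noindent\emph{Lower dimensions.}
When $n\leqslant4$ no bending is needed. Take $a=a'=0$, $\varphi=q$, $T=\theta^{-2}$
and $b=\Gamma\theta^2B(q,\theta^2v,\theta y)$, where $\int_0^1B(0,v,0)\,dv=1$. The data
of $b$ are $O(\Gamma\theta^{(5-n)/2})$, and the same expansion gives (a)--(c). This
proves part (1) of Theorem \ref{T3}.

For $n=2$, the same argument applies to the cubic system $\Box b=0$,
$\Box z=2(\partial_tb)^2\partial_qz$. Choose
$\partial_tb=\Gamma^{1/2}\theta B(q,\theta^2v,\theta y)$ with
$\int_0^1B(0,v,0)^2dv=1$. The data of $b$ are then $O((\Gamma\theta)^{1/2})$, so
\eqref{bound} fails.

\subsection{Two metrics}

For any $n\geqslant2$, consider
\[
 \Box a=\Box b=0,\qquad\Box z_1=2b\,\partial_qz_2,\qquad
 \Box z_2+2\partial_q(a\,\partial_qz_2)=2b\,\partial_qz_1 .
\]
Let $T\to\infty$ and $\Gamma=T^{1/3}$. Let $\alpha=\alpha_0(v/T)$, where $\alpha_0$ is a
real Schwartz function with compact spectrum and
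$\frac12\leqslant\alpha_0\leqslant1$ on $[0,1]$. The free wave
$\mathcal W=\mathcal P(e^{iv}\alpha\chi(y))$ has bounded derivatives and data of size
$O(T^{1/2})$. Take
\[
 b=\Gamma T^{-1}\operatorname{Re}\mathcal W,\qquad
 a=\lambda^{-1}\operatorname{Im}\mathcal W .
\]
Their data tend to zero, and (a) holds.

With the phase $q$, the transport equations are
\[
 \partial_vZ_1=bZ_2,\qquad\partial_vZ_2=bZ_1-i\lambda aZ_2 .
\]
The coefficients have bounded derivatives, and the propagator from $v'$ to $v$ has norm
at most $e^{C\Gamma|v-v'|/T}$. So all amplitudes in the expansion, and their
derivatives, are bounded by $e^{C\Gamma|v|/T}$ times powers of $T$. Starting from
$Z=(\chi(q,y),0)$ on $v=0$, we obtain (b).

On the ray $q=y=0$, put $Y=e^{-i\alpha\cos v}Z_2$. Then
\[
 Z_1'=\beta Y,\qquad Y'=\bar\beta Z_1+O(T^{-1})Y,\qquad
 \beta=\Gamma T^{-1}\alpha\cos v\;e^{i\alpha\cos v}.
\]
The integral of $\beta$ over a period in $[0,T]$ is $i\gamma\Gamma/T+O(T^{-1})$, where
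\[
 \gamma=\int_0^{2\pi}\alpha\cos v\,\sin(\alpha\cos v)\,dv\gtrsim1
\]
and $\alpha$ is frozen. Over that period, the vector $(Z_1+iY,Z_1-iY)$ is therefore
multiplied by
\[
 \operatorname{diag}(1+\gamma\Gamma/T,\ 1-\gamma\Gamma/T)+O(T^{-1}).
\]
For large $\Gamma$ this preserves the cone $|Z_1-iY|\leqslant|Z_1+iY|$, and on that cone
it expands $|Z_1+iY|$ by at least $1+c\Gamma/T$. Hence $|Z|\geqslant e^{c\Gamma}$ at
$v=T$. The derivative bounds extend this to a ball of radius $e^{-C\Gamma}$.

It remains to check that the correction terms do not cancel this growth. Put
$\mathcal G(v)=\exp(\frac{\Gamma}{2\pi T}\int_0^v\gamma)$. The same calculation gives
$|Z|\sim\mathcal G$ on the central ray, and it bounds the propagator there by
$C\mathcal G(v)/\mathcal G(v')$ for $0\leqslant v'\leqslant v\leqslant T$. By induction,
all amplitudes and their derivatives on this ray are bounded by $\mathcal G$ times
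powers of $T$. So the corrections are $o(\mathcal G)$ on the ray, and the lower bound
holds for $z_J$ itself, first at the point $v=T$ and then on a ball as above. This gives
(c) and completes the proof of Theorem \ref{T3}.\qed

\end{document}
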